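\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{letterdef}{Definition}}
\renewcommand{\theletterdef}{\Alph{letterdef}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{letterthm}[letterdef]{Theorem}
\newtheorem{lettercor}[letterdef]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
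\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Uniqueness of Cartan subalgebras and W$^*$-superrigidity\vspace{0.5ex}\\
for dense groups of hyperbolic isometries}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that for every countable dense group $\Gamma$ of orientation preserving isometries of $X = \bH^2$, $\bH^3$ or $S^2$, the factor $L^\infty(X) \rtimes \Gamma$ has a unique Cartan subalgebra up to unitary conjugacy. We deduce that $\PSL(2,\cO) \actson \bH^2$ is W$^*$-superrigid whenever $\cO$ is a countable subfield of $\R$, or a ring of real algebraic numbers with two independent units. This includes $\PSL(2,\Q)$ and settles the case of infinitely many primes, which was left open by Drimbe and Vaes. We also prove that $L(\Gamma)$ has no Cartan subalgebra for any nonamenable countable subgroup $\Gamma$ of $\PSL(2,\C)$.
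\end{abstract}

\section{Introduction}

An essentially free ergodic action $\Gamma \actson (X,\mu)$ is W$^*$-superrigid when it can be reconstructed from the factor $L^\infty(X) \rtimes \Gamma$, see Section \ref{sec.superrigid}. A proof usually has two parts. One shows that the factor determines its Cartan subalgebra $L^\infty(X)$, and one shows that the action is orbit equivalence (OE) superrigid. For probability measure preserving (pmp) actions, the first part was achieved for large classes of groups in \cite{OP07,PV11,PV12,BIP18}.

The first natural W$^*$-superrigid actions with an infinite invariant measure were found by Drimbe and Vaes. By \cite[Theorem A]{DV21}, if $\cS$ is a \emph{finite} set of primes, the action of $\PSL(2,\Z[\cS^{-1}])$ on the hyperbolic plane $\bH^2$ is W$^*$-superrigid precisely when $|\cS| \geq 2$. For infinite $\cS$, they proved OE-superrigidity and left W$^*$-superrigidity open, because uniqueness of the Cartan subalgebra was not available \cite[Proposition 4.5]{DV21}. Our first result answers this question, for a much wider class of rings.

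\begin{letterthm}\label{thm.rings}
Let $\cO \subset \R$ be a countable subring satisfying one of the following conditions.
\begin{enumerate}
\item $\cO$ is a field.
\item $\cO$ consists of algebraic numbers and has two multiplicatively independent units.
\end{enumerate}
Then $\PSL(2,\cO) \actson \bH^2$ is cocycle superrigid with countable targets, OE-superrigid and W$^*$-superrigid. In particular, this holds for $\PSL(2,\Z[\cS^{-1}])$ for every finite or infinite set of primes $\cS$ with $|\cS| \geq 2$, and thus for $\PSL(2,\Q)$.
\end{letterthm}

Theorem \ref{thm.rings} is deduced from the following uniqueness theorem. It requires no arithmeticity, finite generation or strong ergodicity.

\begin{letterthm}\label{thm.dense}
Let $G$ be $\PSL(2,\R)$, $\PSL(2,\C)$ or $\SO(3)$. Let $P < G$ be a proper closed subgroup that is compact or a lattice. For every countable dense subgroup $\Gamma < G$, the factor $L^\infty(G/P) \rtimes \Gamma$ has a unique Cartan subalgebra up to unitary conjugacy.
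\end{letterthm}

In infinite measure, such a result was available for projections of lattices in finite products of rank one groups, by \cite{BDV17} and the proof of \cite[Theorem 4.4]{DV21}, and for nonamenable actions of free groups, by \cite{HV12}. The three groups in Theorem \ref{thm.dense} are exactly the connected simple Lie groups with trivial center that are weakly amenable as discrete groups \cite{KL14}.

\begin{lettercor}\label{cor.equivalence}
Let $X$ be $\bH^2$, $\bH^3$ or $S^2$, and let $\Gamma$ be a countable dense subgroup of the group of orientation preserving isometries of $X$. For the action $\Gamma \actson X$, cocycle superrigidity with countable targets, OE-superrigidity and W$^*$-superrigidity are equivalent.
\end{lettercor}

For instance, $\SO^+(3,1,\Q) \actson \bH^3$ and $\SO(3,\Q) \actson S^2$ are W$^*$-superrigid, see Remark \ref{rem.examples}.

Our method also applies to abstract pmp actions. To state the result, we need an asymptotic version of the property of not being induced.

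\begin{letterdef}\label{def.noninduced}
A nonsingular action $\Gamma \actson (X,\mu_0)$ on a probability space is \emph{strongly noninduced} if the following holds. Let $\Sigma_n < \Gamma$ be subgroups such that each $g \in \Gamma$ lies in $\Sigma_n$ for all large $n$. Let $f_n : X \to I_n$ be Borel maps to countable $\Sigma_n$-sets such that
$$\mu_0(\{x \mid f_n(g x) \neq g f_n(x)\}) \to 0 \quad\text{for all $g \in \Gamma$.}$$
Then there are $i_n \in I_n$ with $\mu_0(\{x \mid f_n(x) = i_n\}) \to 1$.
\end{letterdef}

This property only depends on the measure class of $\mu_0$. The \emph{trace field} of $\Gamma < \PSL(2,\C)$ is the field generated by the numbers $\tr^2(g) = (\tr g)^2/\det g$, $g \in \Gamma$. Following \cite{PV11}, a group is \emph{Cartan-rigid} if the crossed products of all its essentially free ergodic pmp actions have a unique Cartan subalgebra up to unitary conjugacy.

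\begin{letterthm}\label{thm.pmp}
Let $\Gamma < \PSL(2,\C)$ be a nonamenable countable subgroup.
\begin{enumerate}
\item The II$_1$ factor $L(\Gamma)$ has no Cartan subalgebra.
\item If the trace field of $\Gamma$ is not a number field, or if $\Gamma$ is finitely generated, then $\Gamma$ is Cartan-rigid.
\item If $\Gamma \actson X$ is an essentially free, strongly noninduced pmp action, for instance a Bernoulli action, then $L^\infty(X) \rtimes \Gamma$ has a unique Cartan subalgebra up to unitary conjugacy.
\end{enumerate}
\end{letterthm}

For finitely generated groups with algebraic entries, Theorem \ref{thm.pmp} follows from the work of Boutonnet, Ioana and Peterson on properly proximal groups \cite{BIP18}. For Bernoulli actions, Ding \cite{Din24} proved uniqueness among the Cartan subalgebras that come from algebraic actions, for a larger class of groups.

We briefly describe the proof. Let $B$ be a Cartan subalgebra. From the relative weak compactness theorem of Popa and Vaes \cite{PV11}, we extract a mean on $\Gamma$, in the spirit of \cite{PV12,BIP18}. It shows that the Fourier coefficients of the unitaries in $B$ are uniformly concentrated on bounded sets, for each absolute value separately. For groups defined over a finitely generated ring, this is enough, by a theorem of Guentner, Higson and Weinberger \cite{GHW04}.

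The main difficulty is to control infinitely many primes at once. Boundedness in each coordinate cannot suffice in general, since an infinite tensor product has Cartan subalgebras of the form $\bigotimes_n v_n A_n v_n^*$. Also, the known nonamenability arguments are not available at a large prime $p$, because a given finitely generated subgroup of $\PSL(2,\Q)$ has finite orbits on the tree of $\PGL(2,\Q_p)$.

The main new argument is Proposition \ref{prop.number-field}. We average the Jones projection of a finite set of large primes over $\cU(B)$. The result commutes with $B$ and almost commutes with the whole factor. It is therefore close to an almost equivariant family of probability measures on a product of trees. We show that these measures are centered at the base point, first for one prime and then, by a gap argument, for any number of primes. For the actions in Theorem \ref{thm.dense}, this step uses the local spectral gap theorem of \cite{BISG15}. Transcendental traces are handled instead by Breuillard's uniform Tits alternative \cite{Bre11}.

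Two questions are not answered here. Among rings of real algebraic numbers, the orders in complex cubic fields are the only ones for which W$^*$-superrigidity of $\PSL(2,\cO) \actson \bH^2$ remains undecided, see Remark \ref{rem.rank-one}. We also do not know whether point~3 of Theorem \ref{thm.pmp} extends to all essentially free ergodic pmp actions of $\PSL(2,\Q)$.

\section{Preliminaries}

\subsection{Superrigidity and Cartan subalgebras}\label{sec.superrigid}

We use the terminology of \cite[Definition 2.1]{DV21}. Let $\Gamma \actson X$ be essentially free, ergodic and nonsingular. The action is \emph{OE-superrigid} if every essentially free, ergodic, nonsingular action $\Lambda \actson Y$ that is stably orbit equivalent with it, is conjugate to an induction of $\Gamma \actson X$. It is \emph{W$^*$-superrigid} if the same conclusion holds as soon as $L^\infty(Y) \rtimes \Lambda$ and $L^\infty(X) \rtimes \Gamma$ are stably isomorphic. It is \emph{cocycle superrigid with countable targets} if every $1$-cocycle into a countable group is cohomologous to a homomorphism.

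A subalgebra $B \subset M$ is \emph{regular} if its normalizer $\cN_M(B)$ generates $M$. A \emph{Cartan subalgebra} is a regular maximal abelian subalgebra with a normal conditional expectation. When $L^\infty(X) \rtimes \Gamma$ has a unique Cartan subalgebra up to unitary conjugacy, OE-superrigidity and W$^*$-superrigidity coincide \cite{FM75}.

For subalgebras $A,B$ of a tracial von Neumann algebra $M$, we write $B \prec_M A$ if there is no net $b_i \in \cU(B)$ with $\|E_A(x b_i y)\|_2 \to 0$ for all $x,y \in M$ \cite{Pop03}. Cartan subalgebras of a II$_1$ factor with $B \prec_M A$ are unitarily conjugate \cite[Theorem A.1]{Pop01}.

\subsection{Matrix groups and absolute values}\label{sec.matrix}

We identify $\PSL(2,\C)$ with $\PGL(2,\C)$ and use the faithful representation $\iota(g) = (\det g)^{-1} g \ot g$. For a subring $R \subset \C$, put $\bG(R) = \iota^{-1}(\SL(4,R))$. If $R$ is a field or a discrete valuation ring, then $\bG(R) = \PGL(2,R)$. The centralizer of a nontrivial element of $\PSL(2,\C)$ is solvable, and nonamenable subgroups are Zariski dense.

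Every countable subgroup of $\PSL(2,\C)$ has the Haagerup property \cite{GHW04} and is weakly amenable \cite[Theorem 1.11]{KL14}. These results are stated for linear groups, and they pass to the quotient by $\{\pm 1\}$.

Let $\Gamma$ be a Zariski dense subgroup of an adjoint semisimple group. By Vinberg's theorem \cite{Vin71}, there is a basis of the Lie algebra in which $\Ad \Gamma$ has its entries in the field generated by $\tr \Ad \Gamma$, and the ambient group has a form over this field. In particular, a Zariski dense $\Gamma < \PSL(2,\C)$ whose trace field is a number field is conjugate into $\bG(k)$ for some number field $k$.

An \emph{absolute value} on a field $k \subset \C$ will always be discrete, or given by an embedding into $\C$. We use the maximum norm on $k^2$ in the first case and the Euclidean norm on $\C^2$ in the second. Define
$$\ell(g) = \log \frac{\|g\|^2}{|\det g|} = \log (\|g\| \, \|g^{-1}\|) \quad\text{for $g \in \bG(k)$.}$$
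Up to a constant factor, $\ell(g)$ is the displacement of the base point $o$ in the Bruhat--Tits tree \cite{Ser80} or in $\bH^3$. So $e^{-t\ell}$ is positive definite for all $t > 0$ \cite[Chapter 2]{BHV08}. In the discrete case, with valuation ring $R$ and residue field $\kappa$, the stabilizer of $o$ is $\bG(R)$. It acts on the set $\bP^1(\kappa)$ of neighbors of $o$ by reduction.

The entries of $\iota(g)$ are bounded by $e^{\ell(g)}$. The following result will turn this into a finiteness statement.

\begin{theorem}[{\cite[Theorem 2.2]{GHW04}}]\label{thm.GHW}
Let $k$ be a finitely generated field and $R \subset k$ a finitely generated subring. There are absolute values $|\cdot|_j$ on $k$, $j \geq 1$, such that $\{r \in R \mid |r|_j \leq C_j \text{ for all } j\}$ is finite for every choice of constants $C_j$.
\end{theorem}

\subsection{A uniform paradoxical inequality}

Fix a nontrivial word $W(x,y)$ in the second derived subgroup of the free group generated by $x^{60}$ and $y^{60}$. Since $\PSL(2,\C)$ contains free groups, every Zariski dense subset contains a pair $s,t$ with $W(s,t) \neq e$.

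\begin{lemma}\label{lem.law}
Let $\kappa$ be a field and let $L < \PGL(2,\kappa)$ be virtually solvable. If $L$ is infinite or $\kappa$ has characteristic zero, then $W(s,t) = e$ for all $s,t \in L$.
\end{lemma}
\begin{proof}
If $L$ is infinite, the identity component of its Zariski closure is nontrivial, connected and solvable. It thus has one or two fixed points in $\bP^1(\overline{\kappa})$. So the squares of $L$ lie in a Borel subgroup, which is metabelian. A finite subgroup in characteristic zero is cyclic, dihedral or of exponent dividing $60$.
\end{proof}

\begin{lemma}\label{lem.paradox}
There is a universal constant $C_0$ with the following property. Let $L$ be a group generated by a finite set $E$ and acting on a disjoint union $I$ of invariant sets $I_j$. Assume that the action on $I_j$ factors through a homomorphism $\pi_j : L \to \PGL(2,\kappa_j)$, for some field $\kappa_j$. Assume that $\pi_j(L)$ is not virtually solvable and acts on $I_j$ with solvable stabilizers. Then every finite, positive, finitely additive measure $\nu$ on $I$ satisfies
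$$\nu(I) \leq C_0 \sum_{s \in E} \|s \nu - \nu\| \; .$$
\end{lemma}
\begin{proof}
First let $\F_2 = \langle s,t \rangle$ act on a set $J$ with cyclic or trivial stabilizers. There is an equivariant map from $J$ to the probability measures on $\F_2 \cup \partial \F_2$. For $r \in \{s^{\pm 1},t^{\pm 1}\}$, let $h_r(i)$ be the mass that the image of $i$ gives to the words starting with $r$. Then $\sum_r h_r \leq 1$ and $h_r(i) + h_{r^{-1}}(r^{-1} i) = 1$. Integrating gives
\begin{equation}\label{eq.free}
\nu(J) \leq \|s\nu - \nu\| + \|t \nu - \nu\| \; .
\end{equation}
By Breuillard's uniform Tits alternative \cite{Bre11}, there is a universal $N$ such that for each $j$, two words of length at most $N$ in $E^{\pm 1}$ freely generate a free subgroup of $\pi_j(L)$. Grouping the $I_j$ according to this pair of words, we partition $I$ into finitely many invariant sets $J$. For the restriction $\nu_J$, inequality \eqref{eq.free} gives $\nu(J) \leq 2N \sum_{s \in E} \|s \nu_J - \nu_J\|$. Sum over $J$.
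\end{proof}

\section{Weak compactness and bounds at one absolute value}\label{sec.mean}

Let $\Gamma < \PSL(2,\C)$ be countable. Let $\Gamma \actson (X,\mu)$ be an ergodic measure preserving action on a standard $\sigma$-finite measure space, not necessarily essentially free. Given a Borel set $U \subset X$ with $\mu(U) = 1$, write
$$|g| = \mu(g U \vartriangle U) \quad\text{and}\quad \Gamma(\eps) = \{g \in \Gamma \mid |g| < \eps\} \; .$$
Note that $|gh| \leq |g| + |h|$ and $|g^{-1}| = |g|$.

\begin{definition}\label{def.admissible}
The set $U$ is \emph{admissible} if for every $\eps > 0$, the set $\Gamma(\eps)$ is Zariski dense and generates $\Gamma$, and finitely many left translates of $\Gamma(\eps)$ cover $\{g \mid \mu(gU \cap U) > 0\}$.
\end{definition}

For a pmp action of a nonamenable $\Gamma$, the set $U = X$ is admissible. In this section and the next, we fix an admissible $U$ and put
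$$p = 1_U \; , \quad M = p(L^\infty(X) \rtimes \Gamma)p \; , \quad A = L^\infty(U) \; , \quad w_g = p u_g p \; .$$
Denote by $\tau$ the canonical tracial state on $M$. We also fix an amenable regular von Neumann subalgebra $B \subset M$.

Every $x \in M$ has a Fourier expansion $x = \sum_g x_g u_g$, where $x_g = E_A(x w_g^*)$ is supported in $U \cap gU$. For $b \in \cU(B)$, the formula $\sigma_b(g) = \|b_g\|_2^2$ defines a probability measure on $\Gamma$. For $Z \subset \Gamma$, put
$$\beta(Z) = \sup_{b \in \cU(B)} \sigma_b(\Gamma \setminus Z) \; .$$
Then $\beta(\bigcap_j Z_j) \leq \sum_j \beta(Z_j)$ for every countable family. \emph{If $\beta(Z) < 1$ for some finite set $Z$, then $B \prec_M A$.}

\begin{proposition}\label{prop.mean}
There is a mean $m$ on $\Gamma$ with the following properties.
\begin{enumerate}
\item If $\psi : \Gamma \to [0,1]$ is positive definite with $\psi(e) = 1$, then $\sigma_b(1-\psi) \leq 4 \, m(1-\psi)$ for all $b \in \cU(B)$. In particular, $\beta(\Sigma) \leq 4 \, m(\Gamma \setminus \Sigma)$ for every subgroup $\Sigma$.
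\item If $f_n \in \ell^\infty(\Gamma)$ satisfy $\|f_n\| \leq 1$ and $m(|f_n(\cdot \, t) - f_n|) \to 0$ for all $t \in \Gamma$, then
$$\limsup_n |m(f_n(g \, \cdot)) - m(f_n)| \leq |g| \quad\text{for all $g \in \Gamma$.}$$
\end{enumerate}
\end{proposition}

\begin{proof}
Define the trace preserving embedding $\Delta : M \to M \ovt L(\Gamma)$ by $\Delta(x_g u_g) = x_g u_g \ot u_g$. Let $Q$ be generated by the normalizer of $\Delta(B)$. Since $\Gamma$ is weakly amenable and $\Delta(B)$ is amenable, \cite[Theorem 5.1]{PV11} applies. It provides a von Neumann algebra $N$, generated by commuting copies of $M$ and $Q^{\rm op}$, and a net of normal states $\om_i$ on $N \ovt L(\Gamma)$ such that
\begin{itemize}
\item $\om_i(x) \to (\tau \ot \tau)(x)$ for all $x \in M \ovt L(\Gamma)$,
\item $\om_i(v \overline{v}) \to 1$ for all $v \in \cU(\Delta(B))$,
\item $\|\om_i \circ \Ad(v \overline{v}) - \om_i\| \to 0$ for all unitaries $v$ normalizing $\Delta(B)$.
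\end{itemize}
Here $\overline{v} = (v^*)^{\rm op} \ot 1$.

Consider the standard form $H = L^2(N) \ot \ell^2(\Gamma)$, with its antiunitary $J$. Let $\xi_i \in H$ be the positive vectors representing $\om_i$. For $x \in M$, write $\lambda(x) = \Delta(x)$ and $\rho(x) = J \Delta(x) J$. Let $D$ be generated by $\lambda(M)$, $\rho(M)$ and $1 \ot \ell^\infty(\Gamma)$. After passing to a subnet, the vector states of the $\xi_i$ converge weak$^*$ to a state $\vphi$ on $D$.

The operators $\overline{v}$ and $J \overline{v} J$ commute with $D$. By the Powers--St{\o}rmer inequality, the third property says that the $\xi_i$ are asymptotically fixed by $v \overline{v} J v \overline{v} J$. We conclude that $\vphi(\lambda(x)) = \tau(x) = \vphi(\rho(x^*))$ and that
\begin{equation}\label{eq.invariance}
\vphi(\lambda(b) S \lambda(b)^*) = \vphi(S) \; , \qquad \vphi(\lambda(v) S \lambda(v)^*) = \vphi(\rho(v)^* S \rho(v))
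\end{equation}
for all $S \in D$, $b \in \cU(B)$ and $v \in \cN_M(B)$. Let $m$ be the restriction of $\vphi$ to $\ell^\infty(\Gamma)$.

1.\ Write $\psi(g) = \langle \pi(g) \zeta,\zeta \rangle$ for a unitary representation $\pi$ on $K$. Define isometries $V_0,V_1 : H \to H \ot K$ by
$$V_0(\xi) = \xi \ot \zeta \; , \qquad V_1(\eta \ot \delta_h) = \eta \ot \delta_h \ot \pi(h)^{-1}\zeta \; .$$
Then $(V_1-V_0)^*(V_1-V_0) = 2(1-\psi)$. Also, $V_1^*(\lambda(x) \ot 1)V_1 = \lambda(m_\psi(x))$, where $m_\psi$ multiplies the $g$'th Fourier coefficient by $\psi(g)$. For $b \in \cU(B)$, we have
$$(\lambda(b) \ot 1) V_1 - V_1 \lambda(b) = (\lambda(b) \ot 1)(V_1-V_0) - (V_1-V_0)\lambda(b) \; .$$
Apply both sides to $\xi_i$ and pass to the limit. The squared norm of the left side tends to $2 - 2\tau(b^* m_\psi(b)) = 2 \sigma_b(1-\psi)$. By \eqref{eq.invariance}, the squared norm of each term on the right tends to $2m(1-\psi)$. This proves 1.

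2.\ Fix $x \in M$ and $v \in \cN_M(B)$. Let $y \in M$ have finitely many nonzero Fourier coefficients. For $f \in \ell^\infty(\Gamma)$, we have $f \rho(y_t u_t) = \rho(y_t u_t) f(\cdot \, t^{-1})$. So the commutators $c_n = [f_n,\rho(y)]$ satisfy $\vphi(c_n^* c_n) \to 0$. Write $\approx$ for equality up to an error of at most $\|x\| \, \|v-y\|_2 + o(1)$. By \eqref{eq.invariance} and the Cauchy--Schwarz inequality,
$$\vphi(\lambda(vx) f_n \lambda(v^*)) = \vphi(\rho(v^*) \lambda(x) f_n \rho(v)) \approx \vphi(\rho(v^* y)\lambda(x) f_n) \approx \vphi(\lambda(x) f_n) \; .$$
Let $y \to v$ and replace $x$ by $v^* x$. We find that
\begin{equation}\label{eq.central}
\vphi(\lambda(x) f_n \lambda(z)) - \vphi(\lambda(zx) f_n) \to 0
\end{equation}
for all $x \in M$ and $z \in \cN_M(B)$. Both terms are linear in $z$ and bounded by $\|x\| \, \|z\|_2$. Since $B$ is regular, \eqref{eq.central} holds for all $z \in M$. Taking $z = w_g$ and $x = w_g^*$ gives
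$$\vphi(\lambda(w_g^* w_g) \, f_n(g \, \cdot)) - \vphi(\lambda(w_g w_g^*) \, f_n) \to 0 \; .$$
The projections $w_g^* w_g$ and $w_g w_g^*$ have trace $1 - |g|/2$, and their images under $\lambda$ commute with $\ell^\infty(\Gamma)$. Point~2 follows.
\end{proof}

We fix such a mean $m$. Let $\Sigma_n$ be increasing subgroups with union $\Gamma$, and denote by $m_n$ the image of $m$ on $\Gamma/\Sigma_n$. Point~2 applies to arbitrary functions on $\Gamma/\Sigma_n$ that are bounded by $1$, so that
\begin{equation}\label{eq.tail}
\limsup_n \|g m_n - m_n\| \leq |g| \quad\text{for all $g \in \Gamma$.}
\end{equation}

\begin{lemma}\label{lem.one-place}
Assume that $\Gamma \subset \bG(k)$ and let $\ell$ be associated with an absolute value on $k$. Then $\beta(\{\ell \leq n\}) \to 0$ as $n \to \infty$.
\end{lemma}
\begin{proof}
If $\ell$ is bounded on some $\Gamma(\eps)$, it is bounded on $\{g \mid \mu(gU \cap U) > 0\}$, and this set supports every $\sigma_b$. So assume that $\ell$ is unbounded on every $\Gamma(\eps)$. It suffices to prove that $c := \lim_n m(\{\ell > n\})$ is zero. Indeed, then $m(1-e^{-t\ell}) \to 0$ as $t \to 0$, and we can apply point~1 of Proposition \ref{prop.mean}.

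Equip $\bP^1$ with the metric $d([x],[y]) = |x \wedge y| / (\|x\| \, \|y\|)$. Each $g$ acts as a bi-Lipschitz map. Choose a unit vector $x_g$ with $\|g x_g\| = \|g\|$ and put $g^+ = [g x_g]$ and $g^- = (g^{-1})^+$. For all $x \neq 0$,
$$d([gx],g^+) = \frac{|\det g| \, |x \wedge x_g|}{\|gx\| \, \|g\|} \leq e^{-\ell(g)} \, \frac{\|g\| \, \|x\|}{\|gx\|} \; .$$
Taking $x = t x_{sgt}$ gives the first of the following inequalities. Multiplying the estimates for $(g,x)$ and $(g^{-1},gx)$ gives the second.
\begin{equation}\label{eq.contract}
d(s^{-1}(sgt)^+,g^+) \leq e^{\ell(s)+\ell(t)-\ell(g)} \; , \qquad d(gz,g^+) \, d(z,g^-) \leq e^{-\ell(g)} \; .
\end{equation}
For a Lipschitz function $h : \bP^1 \to [0,1]$, put $f_n(g) = 1_{\{\ell > n\}}(g) \, h(g^+)$ and $\nu(h) = \lim_n m(f_n)$. For every constant $C$, we have $m(\{|\ell - n| \leq C\}) \to 0$. So by \eqref{eq.contract}, point~2 of Proposition \ref{prop.mean} applies to $f_n$ and gives $|\nu(h \circ g) - \nu(h)| \leq |g|$.

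For $Y \subset \bP^1$, put $\nu^*(Y) = \inf \{\nu(h) \mid h|_Y = 1\}$. Then $\nu^*$ is subadditive, $\nu^*(\bP^1) = c$ and $|\nu^*(gY) - \nu^*(Y)| \leq |g|$. For sets $Y_i$ at positive distance from each other, $\sum_i \nu^*(Y_i) \leq c$.

Fix $\eps > 0$. By \eqref{eq.contract}, we have $\bP^1 = Y^- \cup g^{-1} Y^+$, where $Y^\pm$ is the closed ball of radius $e^{-\ell(g)/2}$ around $g^\pm$. Since $\ell$ is unbounded on $\Gamma(\eps)$, there are arbitrarily small balls $Y$ with $\nu^*(Y) \geq (c-\eps)/2$.

By Zariski density, choose $s_1,\ldots,s_5 \in \Gamma(\eps)$ such that no two of the quadratic forms $Q_{ij}(x) = s_i x \wedge s_j x$, $i<j$, have a common zero in $\bP^1(\overline{k})$. For any two such forms $Q,Q'$, the monomials $x_1^3$ and $x_2^3$ lie in the ideal $(Q,Q')$. Hence $\max(|Q(x)|,|Q'(x)|)/\|x\|^2$ is bounded below. We thus find $\delta > 0$ such that for each $z \in \bP^1$, at most one pair $i<j$ satisfies $d(s_i z,s_j z) < \delta$.

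So if the ball $Y$ is small enough, four of the sets $s_i Y$ are at positive distance from each other. Then $4((c-\eps)/2 - \eps) \leq c$, that is, $c \leq 6\eps$. Since $\eps$ is arbitrary, $c = 0$.
\end{proof}

\begin{lemma}\label{lem.fg-ring}
Assume that $\Gamma \subset \bG(k)$ for a finitely generated field $k$. If $\beta(\Gamma \cap \bG(R)) < 1$ for a finitely generated subring $R \subset k$, then $B \prec_M A$.
\end{lemma}
\begin{proof}
Let $\ell_j$ be associated with the absolute values of Theorem \ref{thm.GHW}. By Lemma \ref{lem.one-place}, choose $n_j$ such that $\beta(\Gamma \cap \bG(R)) + \sum_j \beta(\{\ell_j \leq n_j\}) < 1$. The set $Z = \Gamma \cap \bG(R) \cap \bigcap_j \{\ell_j \leq n_j\}$ is finite and $\beta(Z) < 1$.
\end{proof}

\section{Uniqueness of Cartan subalgebras, proof of Theorem \ref{thm.pmp}}\label{sec.unique}

We keep the notation of Section \ref{sec.mean}. Theorems \ref{thm.dense} and \ref{thm.pmp} both follow from the next result.

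\begin{theorem}\label{thm.general}
Let $U$ be admissible and let $B \subset M$ be amenable and regular. Assume that $\Gamma$ is finitely generated, or that its trace field is not a number field, or that $\Gamma \actson X$ is strongly noninduced. Then $B \prec_M A$.
\end{theorem}

We distinguish three cases, according to the field of definition of $\Gamma$.

\begin{proposition}\label{prop.infinite-field}
If $\Gamma$ is not contained in $\bG(k)$ for any finitely generated field $k$, then $B \prec_M A$.
\end{proposition}
\begin{proof}
Choose increasing finitely generated fields $k_n$ such that the subgroups $\Sigma_n = \Gamma \cap \bG(k_n)$ exhaust $\Gamma$. If $g \in \Gamma \setminus \Sigma_n$, there is an automorphism $\alpha$ of $\C$ over $k_n$ with $\alpha(g) \neq g$. Applying $\alpha$ to $g^{-1} h g$, we see that
\begin{equation}\label{eq.malnormal}
\text{every $h \in \Sigma_n \cap g \Sigma_n g^{-1}$ commutes with the nontrivial element $\alpha(g) g^{-1}$.}
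\end{equation}
So $\Sigma_n$ acts with solvable stabilizers on the nontrivial cosets in $\Gamma/\Sigma_n$. Given $\eps > 0$, take $s_1,s_2 \in \Gamma(\eps)$ with $W(s_1,s_2) \neq e$. Lemmas \ref{lem.law} and \ref{lem.paradox} and \eqref{eq.tail} give $\limsup_n m(\Gamma \setminus \Sigma_n) \leq 2 C_0 \eps$. Thus $m(\Sigma_n) \to 1$.

Now put $\eps = 1/200$ and fix $\Sigma = \Sigma_n$ with $m(\Sigma) > 1-\eps$. Since $\Gamma(\eps)$ generates $\Gamma \neq \Sigma$, we can take $t \in \Gamma(\eps) \setminus \Sigma$. By \eqref{eq.malnormal}, $\Sigma \cap t \Sigma t^{-1}$ centralizes some $z \neq e$. By Zariski density, take $s \in \Gamma(\eps)$ such that $z$ and $szs^{-1}$ have no common fixed point in $\bP^1(\C)$. Their common centralizer is finite. So with $E = \{e,t,s,st\}$, the group $\bigcap_{g \in E} g \Sigma g^{-1}$ is finite.

Let $F_j$ be increasing finite sets containing $e$ and exhausting $\Gamma$. For every $h \in \Gamma$, we have $m(\Sigma F_j h \vartriangle \Sigma F_j) \to 0$. Indeed, for each finite $F$, both sets eventually contain $\Sigma F$, and the $\limsup$ is then at most $\lim_j m(\Sigma F_j) - m(\Sigma F)$. By point~2 of Proposition \ref{prop.mean}, we get that $m(g \Sigma F_j) > 1 - 3\eps$ for all $g \in E$ and large $j$.

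Fix such a $j$ and put $Z = \bigcap_{g \in E} g \Sigma F_j$. Then $m(Z) > 1-12\eps$. Since $g \Sigma F_j$ is a finite union of right cosets of $g \Sigma g^{-1}$, the set $Z$ is finite. By the Haagerup property, choose a positive definite $\psi : \Gamma \to [0,1]$ in $c_0(\Gamma)$, with $\psi(e) = 1$ and $\psi > 1-\eps$ on $Z$. The set $Z' = \{\psi \geq 1/2\}$ is finite and $\beta(Z') \leq 8 \, m(1-\psi) \leq 104 \, \eps < 1$.
\end{proof}

\begin{proposition}\label{prop.transcendental}
Assume that $\Gamma \subset \bG(k)$ for a finitely generated field $k$, and that $\tr^2(g)$ is transcendental for some $g \in \Gamma$. Then $B \prec_M A$.
\end{proposition}
\begin{proof}
Fix $\eps > 0$ with $20 C_0 \eps < 1$. In $\SL(2,\C)$, the trace of a word is a rational polynomial in the traces of products of at most three of its letters, see \cite[Section 3.5]{MR03}. Since $\Gamma(\eps)$ generates $\Gamma$, we find $s_3 \in \Gamma(3\eps)$ such that $\theta = \tr^2(s_3)$ is transcendental. Take $s_1,s_2 \in \Gamma(\eps)$ with $W(s_1,s_2) \neq e$ and put $L = \langle s_1,s_2,s_3 \rangle$.

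Choose a finitely generated ring $R$ with fraction field $k$ such that $L \subset \bG(R)$ and such that some entry of $\iota(W(s_1,s_2)) - 1$ is a unit of $R$. After inverting one more element, we may assume by generic smoothness that $R$ is smooth over $\Z[\theta]$. So $R$ is normal, and flat over $\Z[\theta]$.

Let $\fp$ be a height one prime of $R$, with residue field $\kappa_\fp$. We claim that the image of $L$ in $\PGL(2,\kappa_\fp)$ is not virtually solvable. Since $W(s_1,s_2)$ has nontrivial image, Lemma \ref{lem.law} proves the claim in characteristic zero. Assume that $\kappa_\fp$ has characteristic $q > 0$. By flatness, $\fp \cap \Z[\theta]$ has height at most one and thus equals $q\Z[\theta]$. The image of $\theta$ is then transcendental over $\F_q$, so that the image of $s_3$ has infinite order. Lemma \ref{lem.law} again proves the claim.

Choose nonzero $r_n \in R$ such that the rings $R_n = R[1/r_n]$ increase to $k$, and put $\Sigma_n = \Gamma \cap \bG(R_n)$. By normality, $\Sigma_n$ is the joint stabilizer of the base points $o_\fp$ of the trees associated with the height one primes $\fp \not\ni r_n$. Enumerate these primes. For a nontrivial coset $g \Sigma_n$, take the first such $\fp$ with $g o_\fp \neq o_\fp$, and then the neighbor of $o_\fp$ in the direction of $g o_\fp$. This defines an $L$-equivariant map
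$$(\Gamma \setminus \Sigma_n)/\Sigma_n \to \bigsqcup_\fp \bP^1(\kappa_\fp) \; .$$
We apply Lemma \ref{lem.paradox} to the image of $m_n$ under this map. By \eqref{eq.tail}, we find that $\limsup_n m(\Gamma \setminus \Sigma_n) \leq 5 C_0 \eps$. So $\beta(\Sigma_n) < 1$ for large $n$, and Lemma \ref{lem.fg-ring} applies.
\end{proof}

Over a number field, the residue fields are finite and the previous argument breaks down.

\begin{proposition}\label{prop.number-field}
Assume that $\Gamma \subset \bG(k)$ for a number field $k$, and that $\Gamma \actson X$ is strongly noninduced. Then $B \prec_M A$.
\end{proposition}
\begin{proof}
Enumerate the finite places of $k$ as $v_1,v_2,\ldots$. For a finite set $F$ of finite places, let $I_F$ be the product of the vertex sets of the corresponding locally finite trees. Let $o \in I_F$ be the base point and $\Gamma_F < \Gamma$ its stabilizer.

For $v \in F$ and a neighbor $y$ of $o_v$, the \emph{branch} $H_{v,y} \subset I_F$ consists of the points $i$ such that the geodesic from $o_v$ to $i_v$ passes through $y$. We call a probability measure on $I_F$ \emph{centered} if every branch has measure at most $1/3$.

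In steps 1 to 3, we fix arbitrary finite sets $F_n \subset \{v_n,v_{n+1},\ldots\}$ and write $I_n = I_{F_n}$ and $\Gamma_n = \Gamma_{F_n}$. Each $g \in \Gamma$ lies in $\Gamma_n$ for all large $n$. Put $\cM_n = L^\infty(X \times I_n) \rtimes \Gamma$, with the trace $\Tr$ given by $\mu$ and the counting measure. We have $M \subset p\cM_n p$. For $Y \subset I_n$, we abbreviate $1_{U \times Y}$ to $1_Y$, and we put $e_n = 1_{\{o\}}$. For all $x \in M$,
\begin{equation}\label{eq.basic}
\Tr(x e_n) = \tau(x) \; , \quad \|1_Y x e_n\|_2^2 = \sum_{g o \in Y} \|x_g\|_2^2 \; , \quad \|[x,e_n]\|_2^2 = 2 \sum_{g \notin \Gamma_n} \|x_g\|_2^2 \to 0 \; .
\end{equation}

{\bf Step 1.} \textit{There are positive $T_n \in p \cM_n p$ commuting with $B$ such that, writing $\xi_n = T_n^{1/2}$,}
$$\Tr(x T_n) = \tau(x) \; , \quad \|[x,\xi_n]\|_2 \to 0 \quad\text{\it for all $x \in M$, and}\quad \Tr(e_n T_n) \geq 1-\beta(\Gamma_n) \; .$$

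Let $\Pi$ be the orthogonal projection of $L^2(p\cM_n p)$ onto the $B$-central vectors. The vector $\Pi(y)$ lies in the $\|\cdot\|_2$-closed convex hull of $\{b y b^* \mid b \in \cU(B)\}$. So $\Pi$ preserves positivity and does not increase $\|\cdot\|$ or $\|\cdot\|_1$. It also commutes with $\Ad v$ for all $v \in \cN_M(B)$.

Put $T_n = \Pi(e_n)$. By \eqref{eq.basic}, for every finite $Y \subset I_n$,
$$\Tr(1_Y T_n) \geq 1 - \beta(\{g \mid g o \in Y\}) \; .$$
For $Y = \{o\}$, this is the required lower bound. By Lemma \ref{lem.one-place} and local finiteness, the right side tends to $1$ when $Y$ increases to $I_n$. So $\Tr(T_n) = 1$.

For positive $x \in M$, we have $\Tr(x b e_n b^*) = \tau(x)$ for all $b \in \cU(B)$. By lower semicontinuity, $\Tr(x T_n) \leq \tau(x)$. Applying this also to $\|x\| p - x$ gives equality. In particular, $\|x \xi_n\|_2 = \|\xi_n x\|_2 = \|x\|_2$ for all $x \in M$.

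For $v \in \cN_M(B)$, the Powers--St{\o}rmer inequality and \eqref{eq.basic} give
$$\|[v,\xi_n]\|_2^2 \leq \|v T_n v^* - T_n\|_1 \leq \|v e_n v^* - e_n\|_1 \leq 2 \, \|[v,e_n]\|_2 \to 0 \; .$$
The linear span of $\cN_M(B)$ is $\|\cdot\|_2$-dense in $M$, so step~1 follows.

{\bf Step 2.} \textit{Let $E$ be the trace preserving conditional expectation of $\cM_n$ onto $L^\infty(X \times I_n)$ and put $\eta_n = E(T_n)^{1/2}$. Then $\|\xi_n - \eta_n\|_2 \to 0$.}

Write $\xi_n = \sum_h \xi_{n,h} u_h$ and define the probability measure $\chi_n(h) = \|\xi_{n,h}\|_2^2$ on $\Gamma$. By step~1,
$$\|(u_g - w_g)\xi_n\|_2^2 = \|\xi_n(u_g - w_g)\|_2^2 = |g|/2 \; .$$
Therefore,
$$\limsup_n \|g \chi_n g^{-1} - \chi_n\|_1 \leq 2 \limsup_n \|u_g \xi_n u_g^* - \xi_n\|_2 \leq 2\sqrt{2|g|} \; .$$
The conjugation action on $\Gamma \setminus \{e\}$ has solvable stabilizers. Apply Lemma \ref{lem.paradox} to $s_1,s_2 \in \Gamma(\eps)$ with $W(s_1,s_2) \neq e$, and let $\eps \to 0$. We obtain $\chi_n(\Gamma \setminus \{e\}) \to 0$, that is, $\|\xi_n - E(\xi_n)\|_2 \to 0$. Since $0 \leq E(\xi_n) \leq \eta_n$ and $\|\eta_n\|_2 = 1$, also
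$$\|\eta_n - E(\xi_n)\|_2^2 \leq 1 - \|E(\xi_n)\|_2^2 \to 0 \; .$$
This proves step~2.

Since $\Tr(a T_n) = \tau(a)$ for all $a \in A$, the formula $\nu^n_x(i) = E(T_n)(x,i)$ defines a probability measure $\nu^n_x$ on $I_n$ for a.e.\ $x \in U$. For all $y \in M$,
\begin{equation}\label{eq.commutator}
\|[y,\eta_n]\|_2^2 = \sum_g \int_{U \cap g^{-1}U} |y_g(gx)|^2 \; \bigl\| (g \nu^n_x)^{1/2} - (\nu^n_{gx})^{1/2} \bigr\|_2^2 \; d\mu(x) \; .
\end{equation}
Taking $y = w_g$ and using steps 1 and 2, we get that
\begin{equation}\label{eq.equivariant}
\int_{U \cap g^{-1}U} \|g \nu^n_x - \nu^n_{gx}\|_1 \, d\mu(x) \to 0 \quad\text{for all $g \in \Gamma$.}
\end{equation}

{\bf Step 3.} \textit{Put $U_n = \{x \in U \mid \nu^n_x \text{ is centered}\}$. If $\mu(U_n) \to 1$, then $\beta(\Gamma_n) \to 0$.}

Let $\nu,\nu'$ be centered and $g \notin \Gamma_n$. Choose $v \in F_n$ with $g o_v \neq o_v$. Let $H$ and $H'$ be the branches at $v$ containing $go$ and $g^{-1}o$. The geometry of the tree gives $I_n = H \cup gH'$. So $(g\nu)(H) \geq 2/3$, while $\nu'(H) \leq 1/3$. Hence $\|g \nu - \nu'\|_1 \geq 2/3$ and $\|(g\nu)^{1/2} - (\nu')^{1/2}\|_2 \geq 1/3$.

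For $b \in \cU(B)$, we have $\sum_g |b_g(x)|^2 = \sum_g |b_g(gx)|^2 = 1$ for a.e.\ $x \in U$. Since $b$ commutes with $\xi_n$, it follows from \eqref{eq.commutator} that
$$\sigma_b(\Gamma \setminus \Gamma_n) \leq 2 \mu(U \setminus U_n) + 9 \, \|[b,\eta_n]\|_2^2 \leq 2 \mu(U \setminus U_n) + 36 \, \|\xi_n - \eta_n\|_2^2 \; .$$
The right side does not depend on $b$. So step~3 is proven.

In the next two steps, we use the following observation. Let $J_n$ be finite $\Gamma_n$-sets and let $h_n : U \to \ell^1(J_n)_+$ satisfy $\int_{U \cap g^{-1}U} \|g h_n(x) - h_n(gx)\|_1 \, d\mu(x) \to 0$ for all $g$. We claim that \emph{in any open interval of positive numbers, there are $r_n$ such that $f_n(x) = \{j \in J_n \mid h_n(x)(j) > r_n\}$ equals a fixed set $Y_n \subset J_n$ outside a set of measure tending to zero. Moreover, each $g \in \Gamma$ preserves $Y_n$ for all large $n$.}

Indeed, the set of levels $r$ at which the superlevel sets of $g h_n(x)$ and $h_n(gx)$ differ has Lebesgue measure at most $\|g h_n(x) - h_n(gx)\|_1$. Integrating over $x$ and summing over $g$ with summable weights, we can choose $r_n$ such that $f_n$ is asymptotically equivariant on each $U \cap g^{-1}U$. By ergodicity, partition $X$ into sets $X_j$ with $g_j X_j \subset U$, where $X_0 = U$ and $g_0 = e$. Extend $f_n$ by $f_n(x) = g_j^{-1} f_n(g_j x)$ if $x \in X_j$ and $g_j \in \Gamma_n$, and arbitrarily elsewhere. These maps are asymptotically equivariant on $X$. The claim now follows from Definition \ref{def.noninduced}.

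{\bf Step 4.} \textit{We have $\beta(\Gamma_{\{v_n\}}) \to 0$.}

Take $F_n = \{v_n\}$. Let $J_n = \bP^1(\kappa_{v_n})$ be the set of neighbors of the base point and put $h_n(x)(y) = \nu^n_x(H_{v_n,y})$. By \eqref{eq.equivariant}, the observation applies, with $r_n \in (1/4,1/3)$. The resulting sets $Y_n$ have at most three elements.

Fix $s_1,s_2 \in \Gamma$ with $W(s_1,s_2) \neq e$. For large $n$, both $s_1^6$ and $s_2^6$ fix $Y_n$ pointwise. If $Y_n \neq \emptyset$, their reductions lie in a common Borel subgroup, so that $W(s_1,s_2)$ is trivial modulo $v_n$. This only happens for finitely many $n$. Hence $Y_n = \emptyset$ for large $n$. So $\mu(U_n) \to 1$ and step~3 applies.

{\bf Step 5.} \textit{If $F_n \subset \{v_n,v_{n+1},\ldots\}$ are finite and $\beta(\Gamma_{F_n}) \leq 1/10$ for all large $n$, then $\beta(\Gamma_{F_n}) \to 0$.}

Apply the observation to $J_n = \{o\}$ and $h_n(x) = \nu^n_x(o)$, with $r_n \in (2/3,3/4)$. By step~1, $\int_U h_n \, d\mu \geq 9/10$. So the set $\{h_n > r_n\}$ has measure at least $3/5$, and its measure must then tend to $1$. A probability measure with mass more than $2/3$ at $o$ is centered. So step~3 applies.

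{\bf Step 6.} \textit{End of the proof.}

Suppose that for every $n$, there is a finite $F_n \subset \{v_n,v_{n+1},\ldots\}$ with $\beta(\Gamma_{F_n}) > 1/20$. Choose $F_n$ minimal. Removing one place and using step~4, we get that
$$\beta(\Gamma_{F_n}) \leq 1/20 + \sup_{j \geq n} \beta(\Gamma_{\{v_j\}}) \leq 1/10$$
for large $n$. This contradicts step~5.

So there is an $n$ such that $\beta(\Gamma_F) \leq 1/20$ for all finite $F \subset \{v_n,v_{n+1},\ldots\}$. Let $R$ be the finitely generated ring of elements of $k$ that are integral at all $v_j$ with $j \geq n$. Then $\Gamma \cap \bG(R)$ is the directed intersection of these groups $\Gamma_F$. Thus $\beta(\Gamma \cap \bG(R)) \leq 1/20$ and Lemma \ref{lem.fg-ring} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.general}]
If $\Gamma$ is finitely generated, it lies in $\bG(R)$ for a finitely generated ring $R$ and we apply Lemma \ref{lem.fg-ring}. In general, by Propositions \ref{prop.infinite-field} and \ref{prop.transcendental}, we may assume that $\Gamma$ is defined over a finitely generated field and has algebraic traces. Then the trace field is a number field, so that the remaining assumption is that the action is strongly noninduced. After a conjugation in $\PSL(2,\C)$, Proposition \ref{prop.number-field} applies.
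\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.pmp}]
The action on a single point is strongly noninduced. A Cartan subalgebra of $L(\Gamma)$ is diffuse and cannot satisfy $B \prec \C 1$, which proves 1. Points 2 and 3 follow from Theorem \ref{thm.general} with $U = X$, together with \cite[Theorem A.1]{Pop01}.

It remains to check that a Bernoulli action is strongly noninduced. Fix a subgroup $\F_2 < \Gamma$. Its representation on $L^2(X) \ominus \C 1$ is a multiple of the regular representation. For $f_n$ as in Definition \ref{def.noninduced}, the indicator functions of the graphs of $f_n$ are almost $\F_2$-invariant unit vectors in $L^2(X) \ot \ell^2(I_n)$. By Fell absorption, they asymptotically belong to $1 \ot \ell^2(I_n)$. This means that $\sum_i \mu(\{f_n = i\})^2 \to 1$.
\end{proof}

\section{Dense subgroups; proofs of Theorems \ref{thm.rings} and \ref{thm.dense} and Corollary~\ref{cor.equivalence}}

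The first point of the following lemma is known, see \cite[Lemma 4.5]{VV22}. The proof of the second point is the connectedness argument used in \cite[Theorem 5.21]{Fur09} and \cite{Ioa14}.

\begin{lemma}\label{lem.connected}
Let $\Gamma$ be a countable dense subgroup of a connected Lie group $G$.
\begin{enumerate}
\item Let $f : G \to I$ be a Borel map to a countable set. Assume that for every $g \in \Gamma$, there is a permutation $\pi_g$ of $I$ with $f(gx) = \pi_g(f(x))$ for a.e.\ $x$. Then $f$ is essentially constant.
\item If $\Gamma \actson G$ is strongly ergodic, then $\Gamma \actson G/P$ is strongly noninduced for every closed subgroup $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu_0$ be a probability measure in the Haar measure class.

1.\ The set $\{x \mid f(xh) \neq f(x)\}$ is $\Gamma$-invariant, so that its measure is $0$ or $1$. This measure depends continuously on $h \in G$ and vanishes for $h = e$. So it always vanishes.

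2.\ By composing with the quotient map, we may assume that $P = \{e\}$. Take $f_n$ as in Definition \ref{def.noninduced}. Put $Z_n(h) = \{x \mid f_n(xh) \neq f_n(x)\}$ and $\phi_n(h) = \mu_0(Z_n(h))$. If $h_n$ stays in a compact set, the sets $Z_n(h_n)$ are asymptotically $\Gamma$-invariant, so that $\phi_n(h_n)(1-\phi_n(h_n)) \to 0$. Each $\phi_n$ is continuous and $\phi_n(e) = 0$. The intermediate value theorem along a path from $e$ to $h$ thus gives $\phi_n(h) \to 0$ for all $h \in G$.

The image of $\mu_0 \times \mu_0$ under $(x,h) \mapsto (x,xh)$ is equivalent with $\mu_0 \times \mu_0$. By dominated convergence, $(\mu_0 \times \mu_0)(\{(x,y) \mid f_n(x) \neq f_n(y)\}) \to 0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.dense}]
View $G$ as a subgroup of $\PSL(2,\C)$ and put $X = G/P$. The action $\Gamma \actson X$ is measure preserving and ergodic. It is essentially free, because the fixed points of a nontrivial element form a proper analytic subset.

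If $P$ is a lattice, take $U = X$. If $P$ is compact, take a nonempty relatively compact open $U \subset X$ and normalize the measure so that $\mu(U) = 1$. In that case, $\Gamma(\eps)$ contains $\Gamma \cap V$ for some open neighborhood $V$ of $e$ in $G$. This set is Zariski dense, and it generates $\Gamma$ because $G$ is connected. The set $\{g \in G \mid gU \cap U \neq \emptyset\}$ is relatively compact, and is thus covered by finitely many sets $gV$ with $g \in \Gamma$. So $U$ is admissible in both cases.

Suppose that the trace field of $\Gamma$ is a number field. The traces of $\Ad \Gamma$ on the real Lie algebra of $G$ are then algebraic. By Vinberg's theorem, $\Ad \Gamma$ has algebraic entries in some basis. Under this hypothesis, \cite[Theorem A]{BISG15} says that $\Gamma \actson G$ has local spectral gap, which implies strong ergodicity. By Lemma \ref{lem.connected}, the action $\Gamma \actson X$ is strongly noninduced. So Theorem \ref{thm.general} applies, whatever the trace field is.

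Let $\mathcal{B}$ be a Cartan subalgebra of the factor $L^\infty(X) \rtimes \Gamma$. It is diffuse and the trace is semifinite on $\mathcal{B}$. After a unitary conjugacy, we may assume that $p = 1_U$ belongs to $\mathcal{B}$. Then $\mathcal{B}p$ is a Cartan subalgebra of $M$. By Theorem \ref{thm.general} and \cite[Theorem A.1]{Pop01}, it is unitarily conjugate with $A$. Since a Cartan inclusion in a semifinite factor is an amplification of any of its finite corners, $\mathcal{B}$ is unitarily conjugate with $L^\infty(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.equivalence}]
By Theorem \ref{thm.dense}, OE-superrigidity and W$^*$-superrigidity are equivalent. By Lemma \ref{lem.connected}, the action is not induced. A normal subgroup of $\Gamma$ whose action admits a fundamental domain is discrete. It is normalized by the dense subgroup $\Gamma$, so that it is central in $G$ and hence trivial. For actions with these two properties, OE-superrigidity is equivalent with cocycle superrigidity with countable targets, by \cite[Lemma 2.4]{DV21} and \cite[Proposition 4.2]{VV22}.
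\end{proof}

To prove Theorem \ref{thm.rings}, we start from the cocycle superrigidity theorem of \cite{DV21} and extend the untwisting to larger groups. Similar extension arguments appear in \cite[Lemma 5.1]{Ioa14} and, for $\SL(n)$ with $n \geq 3$, in \cite[Theorem 4.4]{VV22}.

\begin{proof}[Proof of Theorem \ref{thm.rings}]
By Corollary \ref{cor.equivalence}, it suffices to prove density and cocycle superrigidity.

{\bf Step 1.} \textit{Finitely generated rings satisfying condition 2.}

Let $K$ be the fraction field of $\cO$. The ring $\cO_K \cO$ is the ring of $V$-integers, for a finite set $V$ of places containing the archimedean ones. The ring $\cO$ contains a nonzero ideal of $\cO_K \cO$. So $\SL(2,\cO)$ is a congruence lattice in $\prod_{v \in V} \SL(2,K_v)$. By Dirichlet's unit theorem, $|V| \geq 3$.

We can therefore write this product as $\SL(2,\R) \times H_1 \times H_2$, where the first factor corresponds to the given embedding of $K$ and both $H_i$ are nontrivial. By strong approximation \cite[Theorem 7.12]{PR94}, $\SL(2,\cO)$ is dense in $\SL(2,\R)$ and both $H_i$ act ergodically on the quotient by the lattice. By \cite[Th\'{e}or\`{e}me 3.1]{Clo02}, these actions are strongly ergodic.

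These are the hypotheses of \cite[Theorem C]{DV21}, which says that $\SL(2,\cO) < \SL(2,\R)$ is essentially cocycle superrigid. The preimage of $\SO(2)$ in the universal cover of $\SL(2,\R)$ is connected. So by \cite[Proposition 3.3]{DV21}, the action $\SL(2,\cO) \actson \bH^2$ is cocycle superrigid with countable targets. The same then holds for $\PSL(2,\cO)$.

{\bf Step 2.} \textit{Arbitrary rings satisfying condition 2.}

Write $\cO$ as an increasing union of finitely generated rings $\cO_n$ satisfying condition~2, and put $\Gamma_n = \PSL(2,\cO_n)$. Let $\om$ be a $1$-cocycle with values in a countable group $\Lambda$. By step~1, we may assume that $\om$ equals a homomorphism $\delta_1$ on $\Gamma_1$. Also, $\om(g,z) = f_n(gz) \delta_n(g) f_n(z)^{-1}$ for $g \in \Gamma_n$, where $\delta_n$ is a homomorphism and $f_n : \bH^2 \to \Lambda$.

It follows that $f_n(gz) = \delta_1(g) f_n(z) \delta_n(g)^{-1}$ for all $g \in \Gamma_1$. By Lemma \ref{lem.connected}, $f_n$ is essentially constant. So $\om(g,\cdot)$ is essentially constant for all $g \in \PSL(2,\cO)$.

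{\bf Step 3.} \textit{Fields.}

By step~2, we may assume that $\om$ equals a homomorphism $\delta$ on $\PSL(2,\Q)$. Write $F_g = \om(g,\cdot)$. For $a \in \cO$ and $c \in \cO^\times$, consider the elements of $\PSL(2,\cO)$ acting on the upper half plane by
$$u(a) : z \mapsto z+a \; , \qquad d(c) : z \mapsto c^2 z \; , \qquad j : z \mapsto -1/z \; .$$
For $q \in \Q$, the cocycle identity gives
\begin{align*}
F_{u(a)}(z+q) \, \delta(u(q)) &= \delta(u(q)) \, F_{u(a)}(z) \; ,\\
F_{d(c)}(z+q) \, \delta(u(q)) &= F_{u(c^2q)}(c^2 z) \, F_{d(c)}(z) \; ,\\
F_{d(c)}(jz) \, \delta(j) &= \delta(j) \, F_{d(1/c)}(z) \; .
\end{align*}
We apply Lemma \ref{lem.connected} to $\Q < \R$, on almost every horizontal line. The first identity shows that each $F_{u(a)}$ only depends on $\Im z$. The second identity then shows the same for each $F_{d(c)}$. By the third, $F_{d(c)} \circ j$ also only depends on $\Im z$. So $F_{d(c)}$ is invariant under the upper and the lower unipotent subgroups of $\PSL(2,\R)$, and is thus essentially constant.

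The elements $g$ for which $F_g$ is essentially constant form a subgroup. It contains $j$ and all $u(c^2) = d(c) u(1) d(c)^{-1}$. Since every element of $\cO$ is a difference of two squares, it contains all $u(a)$. So it equals $\PSL(2,\cO)$, and $\om$ is a homomorphism.
\end{proof}

\begin{remark}\label{rem.examples}
Let $\cS$ be any set of primes. By \cite[Propositions 3.3 and 4.1]{DV21} and Corollary \ref{cor.equivalence}, the action $\SO^+(3,1,\Z[\cS^{-1}]) \actson \bH^3$ is W$^*$-superrigid if $|\cS| \geq 2$. Similarly, $\SO(3,\Z[\cS^{-1}]) \actson S^2$ is W$^*$-superrigid if $\cS$ contains two odd primes. Taking for $P$ a lattice in Theorem \ref{thm.dense}, we also see that the W$^*$-statement in \cite[Corollary D]{DV21} holds without the assumption that $\cS$ is finite.
\end{remark}

\begin{remark}\label{rem.rank-one}
In the notation of step~1 above, the unit group of a finitely generated ring of algebraic numbers has rank $|V|-1$. So the rings of real algebraic numbers that are not covered by Theorem \ref{thm.rings} are $\Z$, the rings $\Z[1/p]$, the orders in real quadratic fields, and the orders in cubic fields with one real place.

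For $\Z$, the action has a fundamental domain. For $\Z[1/p]$ and for quadratic orders, the orbit equivalence relation is treeable, by the proofs of \cite[Theorem A and Proposition 4.2]{DV21}, and superrigidity fails. For cubic orders, Theorem \ref{thm.dense} still gives uniqueness of the Cartan subalgebra. What remains open is cocycle superrigidity, which is not expected to hold according to \cite[Remark 4.3]{DV21}.
\end{remark}

\end{document}
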